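\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\title{$L^p$-gradient harmonic maps into closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HL}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\laps}[1]{\Delta^{\frac{#1}{2}}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\sloppy
\subjclass[2020]{58E20, 35B65, 35J92, 35R11}

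\begin{abstract}
For every $s\in(0,n)$ we prove H\"older continuity of the critical points of
\[
 E_s(v):=\int_{\R^n}|\nabla^s v|^{\frac ns}
\]
among maps which locally take values in an arbitrary smooth closed manifold. We assume neither a symmetry of the target nor any additional integrability of the map. The same holds with $\laps{s}$ in place of $\nabla^s$.

For $s=1$ this shows that all weakly $n$-harmonic maps from domains in $\R^n$ into closed manifolds are H\"older continuous, which extends H\'elein's theorem to every dimension.
\end{abstract}

\maketitle

\section{Introduction}
Let $s\in(0,n)$ and $p:=\frac ns$. Let $\Omega\subset\R^n$ be open, and let $\cN\subset\R^N$ be a smooth compact submanifold without boundary. Schikorra \cite{Sch14} studied the energy
\[
 E_s(v):=\int_{\R^n}|\nabla^s v|^p,\qquad v:\R^n\to\R^N,\quad v(\Omega)\subset\cN,
\]
where $\nabla^s$ has the symbol $i\xi|\xi|^{s-1}$. He proved that its critical points are H\"older continuous if $\cN$ is a round sphere or a special orthogonal group. For the related energy
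\[
 \tilde E_s(v):=\int_{\R^n}|\laps{s}v|^p,
\]
where $\laps s$ has the symbol $|\xi|^s$, Da Lio and Schikorra treated spheres in \cite{DS14}. In \cite{DS17}, building on \cite{DR11}, they treated general targets if $p\le2$, and for $p>2$ under the extra assumption that $\laps su$ lies in the Lorentz space $L^{(p,2)}$.

The critical points of $E_1$ are the weakly $n$-harmonic maps. For $n=2$ they are regular by H\'elein's theorem \cite{Hel91}, see also Rivi\`ere \cite{Riv07}. For $n\ge3$ their continuity is a long-standing problem, surveyed in \cite{SS17}. It is known for spheres \cite{Fuc93,Str94} and homogeneous targets \cite{TW95}. For general targets it is known if $u\in W^{n/2,2}$ \cite{MPS23} and, more generally, if $\nabla u\in L^{(n,2)}$, by Martino and Schikorra \cite{MS23}. These last results treat the equation as a system with an antisymmetric potential. Recent examples \cite{MS26,Sgh26} show that this structure alone does not imply continuity when $n\ge3$.

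We remove all of these additional assumptions. Let $\pi$ be the nearest point projection onto $\cN$, extended from a tubular neighbourhood to a map in $C_c^\infty(\R^N,\R^N)$. As usual, elements of $\dot H^{s,p}(\R^n)$ are realized in $BMO$.

\begin{theorem}\label{th:main}
Let $s\in(0,n)$, $p=\frac ns$, and $D=\nabla^s$ or $D=\laps s$. Let $u\in BMO(\R^n,\R^N)$ satisfy $Du\in L^p(\R^n)$ and $u\in\cN$ a.e.\ in $\Omega$. Assume that
\[
 \frac{d}{dt}\Big|_{t=0}\int_{\R^n}|Du_t|^p=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega,\R^N),
\]
where $u_t=\pi(u+t\varphi)$ in $\Omega$ and $u_t=u$ elsewhere. Then $u\in C^{0,\alpha}_{loc}(\Omega)$ for some $\alpha=\alpha(n,s,N)>0$.
\end{theorem}

For $D=\nabla$ the equation is local, so multiplication by a cutoff function gives the following.

\begin{corollary}\label{co:main}
For $n\ge2$, every weakly $n$-harmonic map $u\in W^{1,n}(\Omega,\cN)$ is locally H\"older continuous.
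\end{corollary}

Besides a choice of frame, the proof uses the dilation invariance of the energy, which general antisymmetric systems do not have. A weak solution is not known beforehand to satisfy a Pohozaev identity. The main point is to find regions where an approximate identity holds, with an error small enough to be useful.

Several tools have predecessors. Section~\ref{s:left} is a weighted form of Iwaniec's stability argument \cite{Iw92}, which was brought to this problem in \cite{Sch14,MS23}. The splitting into normal and tangential parts follows \cite{DR11,Sch14,DS17}. The frame in Section~\ref{s:tangential} replaces H\'elein's Coulomb frame, and is built scale by scale in the manner of Tao \cite{Tao01}. The cutoff in Section~\ref{s:cut} is that of Harvey and Polking \cite{HP70}, and Lemma~\ref{la:conc} is in the spirit of Lions \cite{Lio85}. Comparison with radial maps, combined with a Pohozaev identity, is the classical way to remove isolated singularities \cite{SU81,DF90}.

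Section~\ref{s:scheme} describes the argument for $s=1$. Section~\ref{s:goal} deduces Theorem~\ref{th:main} from four propositions, which are proved in Sections~\ref{s:left}--\ref{s:neck}.

We write $RB$ for the concentric dilate of a ball $B$, $(f)_B$ for a mean value, and $\|\cdot\|_{p,X}$ for the norm of $L^p(X)$. The Hardy--Littlewood maximal operator is $\HL$, and $[D,\psi]f=D(\psi f)-\psi Df$. We say that a function has \emph{bounded derivatives} if it is uniformly bounded together with its derivatives up to a sufficiently high order, depending only on $n$ and $s$. Constants in $\aleq$ may depend on $n,s,\cN$, on $u$, and on the ball $B_*$ fixed below. They never depend on the small balls or on the parameter $\lambda$. Standard facts on Littlewood--Paley theory, weights and pseudodifferential operators are used as in \cite{Ste93,Tay91}.

\section{The scheme of the proof for \texorpdfstring{$n$}{n}-harmonic maps}\label{s:scheme}
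This section is informal and is not used later. On a small ball $u$ has small mean oscillation $\lambda$, and $u/\lambda$ maps into the almost flat manifold $\cN/\lambda$. The obstruction to a decay estimate is the fundamental solution $\xi\log|x|$ of the $n$-Laplace system. It oscillates equally on all scales, and it has a nonzero flux
\[
 \int_{\partial B}|\nabla u|^{n-2}\partial_\nu u .
\]
We measure the flux near $B$ by a number $w(B)$, and call $B$ \emph{charged} if $w(B)\approx\lambda^{n-1}$. If there are no small charged balls, then $u$ is H\"older continuous.

The equation gives $w(B)\aleq\int_B|\nabla u|^n$. For charged balls a good frame improves this to $w(B)^\beta\aleq\int_B|\nabla u|^n$ with some $\beta<1$. Hence $\sum w(B_i)^\beta$ is bounded over all disjoint families of charged balls, and we can take an almost maximizing family. Since $\beta<1$, splitting a flux into several parts would increase the sum. So inside some ball of the family the flux, normalized to be $1$, stays concentrated near one point.

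We follow it to smaller scales. The flux tends to zero eventually, so it has changed by a given small amount $\delta$ across some annulus, the \emph{neck}. By almost maximality, the charged balls inside the neck carry a total flux of order at most $\delta^{1/\beta}$. We cut them out, and compare what remains with a map $\gamma(\log|x|)$, where $\gamma$ is nearly a geodesic. Geodesics have constant speed. The corresponding Pohozaev identity shows that the size of the flux changes by at most $C\delta^{1/\beta}$, however long the neck is. For small $\delta$ this is a contradiction.

\section{The goal}\label{s:goal}
Set $A(\xi):=|\xi|^{p-2}\xi$, $W:=A(Du)$, $\Pi:=d\pi$ and $\Pi^\perp:=I-\Pi$. For $y\in\cN$, $\Pi(y)$ is the orthogonal projection onto $T_y\cN$. The Euler--Lagrange equation reads
\begin{equation}\label{eq:EL}
 \int_{\R^n}W\cdot DV=0
\end{equation}
for $V=\Pi(u)\varphi$. The space $H^{s,p}\cap L^\infty$ is an algebra which is stable under smooth compositions. Hence, by mollification and weak convergence, \eqref{eq:EL} holds for every $V\in H^{s,p}\cap L^\infty$ with compact support in $\Omega$ which is \emph{tangential}, i.e.\ $V=\Pi(u)V$.

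We choose exponents in the following order. Take $1<q_0<\min\{2,p\}$ with $\frac1{q_0}<\frac12+\frac1p$, and
\[
 \theta:=\tfrac1{10}\min\{1,s,\tfrac n{q_0}-s\},\qquad 0<\alpha<\tfrac{\theta}{2p+2},\qquad \kappa:=\tfrac{\alpha\theta}{s^2}.
\]
Then take $q\in(q_0,p)$ so close to $p$ that, with $r:=\frac q{q-p+1}>p$,
\[
 p-q\le\kappa,\qquad \tfrac nq-\tfrac nr<\theta .
\]
Section~\ref{s:left} imposes one more smallness condition on $\alpha$ and $p-q$, depending only on $n,s,N$. Note that $r'=\frac q{p-1}$. We abbreviate $s_1:=s-\frac nr=(p-1)(\frac nq-s)$ and $p_0:=\min\{1,p-1\}$.

Fix a ball $B_*\Subset\Omega$. We may assume $Du\not\equiv0$. For a ball $B=B_\rho(x)$ let
\[
 a(B):=\rho^s\Big(\fint_B|Du|^q\Big)^{\frac1q},\qquad m(B):=\sup_{B'\subset B}a(B'),\qquad \Lambda(B):=\sup_{R\ge1}R^{-\alpha}m(RB).
\]
Since $a(B)\aleq\|Du\|_{p,B}$, we have $\Lambda(B)\to0$ uniformly as $\rho\to0$.

Fix a radial, radially nonincreasing $\eta\in C_c^\infty(B_{1/2})$ with $\eta=1$ on $B_{1/4}$. A \emph{test function on $B$} is a map $\varphi:\R^n\to\R^N$ with
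\[
 \supp\varphi\subset\tfrac12\overline B,\qquad|\varphi|\le1,\qquad\rho^{s_1}\|D\varphi\|_r\le\|D\eta\|_r .
\]
Such maps belong to $C^{0,s_1}$. We define
\[
 w(B):=\sup_\varphi\int W\cdot D\varphi,\qquad F(B):=\int W\,D\big[\eta\big(\tfrac{\cdot-x}\rho\big)\big]\in\R^N,
\]
where the supremum is over all test functions on $B$. The vector $F(B)$ is the flux. The definitions and the kernel bound \eqref{eq:kernel} give, for $B'\subset B$ and $R\ge1$,
\begin{equation}\label{eq:trivial}
 \Lambda(B')\le\Lambda(B),\qquad\Lambda(RB)\le R^\alpha\Lambda(B),\qquad|F(B)|\le w(B)\aleq\Lambda(B)^{p-1}.
\end{equation}
Call $B$ \emph{heavy} if $m(B)\ge\frac12\Lambda(B)$. Heavy balls come from a stopping time: given $C>0$, if $\rho$ is the largest dyadic number with $m(B_\rho(x))>C\rho^\alpha$, then
\begin{equation}\label{eq:stop}
 B_\rho(x)\text{ is heavy,}\qquad C\rho^\alpha<\Lambda(B_\rho(x))\le2C\rho^\alpha .
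\end{equation}

\begin{proposition}\label{pr:left}
There are $K\ge2$ and $c_0\in(0,1]$ such that for every heavy ball $B$ there is a ball $B'\subset KB$ with $w(B')\ge c_0\max\{\Lambda(B),\Lambda(B')\}^{p-1}$.
\end{proposition}

Call $B$ \emph{charged} if $w(B)\ge c_0\Lambda(B)^{p-1}$. Our goal is the following.

\begin{lemma}\label{la:goal}
The radii of the charged balls contained in $B_*$ have a positive lower bound.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{la:goal} and Proposition~\ref{pr:left}, no sufficiently small ball centred in $\frac12B_*$ is heavy. Since $m$ is bounded, \eqref{eq:stop} with a large $C$ shows that $m(B_\rho(x))\le2C\rho^\alpha$ for all $x\in\frac12B_*$ and $\rho>0$. Lemma~\ref{la:poincare} and Campanato's theorem give $u\in C^{0,\alpha}(\frac14B_*)$.
\end{proof}

Lemma~\ref{la:goal} rests on three more propositions. In the first two, $B$ is any sufficiently small ball centred in $B_*$.

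\begin{proposition}\label{pr:frame}
There is $\beta\in(0,1)$ such that $w(B)^\beta\aleq\int_B|Du|^p$ whenever $B$ is charged.
\end{proposition}

For an open set $O$ let
\[
 \sigma(O):=\sup\Big\{\Big(\sum_iw(B_i)^\beta\Big)^{\frac1\beta}:\ B_i\subset O\text{ disjoint charged balls}\Big\}.
\]
The set function $\sigma^\beta$ is monotone, and superadditive on disjoint sets.

\begin{proposition}\label{pr:cut}
$w(B)\aleq\sigma(B)+\Lambda(B)^{p-1+p_0}$.
\end{proposition}

Let $C_0:=c_0^{-1/(p-1)}$ and let $\lambda_0$ be a small constant. If $B=B_\rho(x)$ with $x\in B_*$, $\lambda\le\lambda_0$ and $\Lambda(B)\le C_0\lambda$, we call
\[
 v:=\lambda^{-1}u(x+\rho\,\cdot)
\]
the \emph{normalized map} at $(B,\lambda)$. When we work with $v$, the symbols $W,m,\Lambda,w,F,\sigma$ refer to $v$, and $\pi,\Pi$ refer to $\cM:=\cN/\lambda$. Heavy and charged balls are preserved by this scaling, and
\begin{equation}\label{eq:norm}
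 \Lambda(B_1)\le C_0,\qquad|\nabla^k\Pi|\aleq\lambda^k\ \ (k\ge0),\qquad\supp\Pi\subset B_{C/\lambda}.
\end{equation}
For integers $j\le0$ put
\[
 \eta_j:=\eta(e^{-j}\cdot),\quad\chi_j:=\eta_j-\eta_{j-1},\quad O_j:=\{\tfrac1{40}e^j<|x|<e^j\},\quad F_j:=F(B_{e^j}),\quad\sigma_j:=\sigma(O_j).
\]
Thus $\supp\chi_0\subset\{\frac1{11}\le|x|\le\frac12\}$. If $B\subset B_*$, then Proposition~\ref{pr:cut} and a partition of unity give
\begin{equation}\label{eq:step}
 |F_j-F_{j-1}|\aleq\sigma_j+\lambda^{p_0}.
\end{equation}
For the modulus of the flux, the errors $\lambda^{p_0}$ do not accumulate:

\begin{proposition}\label{pr:neck}
There are $\delta_0>0$ and $C$ with the following property. Let $v$ be normalized at $(B,\lambda)$ with $B\subset B_*$, and let $J<0$. If $\sum_{j=J}^0\sigma_j\le\delta_0$ and $\big||F_j|-1\big|\le\delta_0$ for $J\le j\le0$, then
\[
 \big||F_0|-|F_J|\big|\le C\sum_{j=J}^0\sigma_j+o(1),
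\]
where $o(1)\to0$ as $\lambda\to0$, uniformly in $B$ and $J$.
\end{proposition}

We need two consequences of Propositions~\ref{pr:left} and~\ref{pr:cut}.

\begin{lemma}\label{la:find}
For $\eps>0$ there is $K_\eps$ such that, for every normalized map, if $K_\eps B\subset B_1$ and $w(B)\ge\eps$, then $K_\eps B$ contains a charged ball $B'$ with $w(B')\ge w(B)$.
\end{lemma}
\begin{proof}
We may assume that $B$ is not charged. Choose $R\ge1$ with $R^{-\alpha}m(RB)\ge\frac12\Lambda(B)$. By \eqref{eq:trivial}, $RB$ is heavy, so $KRB$ contains a charged ball $B'$ with $w(B')\ge c_0\Lambda(B)^{p-1}>w(B)$. Moreover $\eps^{1/(p-1)}\aleq R^{-\alpha}m(RB)\aleq(R^{-1}+K_\eps^{-1})^\alpha$. For large $K_\eps$ this forces $KR\le K_\eps$.
\end{proof}

To avoid repeated subsequences, in the rest of this section $\lim$ denotes the limit in $k$ along a fixed free ultrafilter.

\begin{lemma}\label{la:conc}
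Let $v_k$ be normalized at balls contained in $B_*$, with $\lambda_k\to0$, $\lim\sigma_k(B_1)\le1$ and $\lim w_k(B_1)\ge\omega>0$. Put
\[
 f(x):=\limsup_{\rho\to0}\ \lim|F_k(B_\rho(x))|,\qquad x\in\overline B_{1/2}.
\]
Then $f(x)\le\lim\sigma_k(B_\rho(x))$ for all $\rho\le\frac12$, and $f(x)\ge\omega^{1/(1-\beta)}$ for some $x$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{la:find}. The set function $\tau:=\lim\sigma_k^\beta$ is superadditive, so $\sum_xf(x)^\beta\le1$. It therefore suffices to show that $\omega\le\sum_xf(x)$.

Fix $\eps>0$. The set $Y$ of those $x\in\overline B_{1/2}$ with $\tau(B_\rho(x))\ge\eps$ for all $\rho$ is finite. For small $\rho$ write $\eta^x=\eta((\cdot-x)/\rho)$, and split a test function on $B_1$ as
\[
 \varphi=\sum_{x\in Y}\varphi(x)\eta^x+\sum_{x\in Y}(\varphi-\varphi(x))\eta^x+\Big(1-\sum_{x\in Y}\eta^x\Big)\varphi .
\]
By Lemma~\ref{la:comm}, each term of the second sum is $C\rho^{s_1}$ times a test function on $B_\rho(x)$. The last term is supported in a compact set which avoids $Y$ and does not depend on $\varphi$. By compactness there is $\rho'\le\rho$ such that $\tau<\eps$ on all balls of radius $\rho'$ centred in that set. A partition of unity and Lemma~\ref{la:comm} write the last term as $C$ times a sum of test functions on such balls $B^l$. These have bounded overlap, and $C$ does not depend on $\eps,\rho,\rho'$. Since $\sum_l\tau(B^l)^{1/\beta}\aleq\eps^{1/\beta-1}$, Proposition~\ref{pr:cut} gives
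\[
 \omega\le\sum_{x\in Y}\big(\lim|F_k(B_\rho(x))|+C\rho^{s_1}\big)+C\eps^{\frac1\beta-1}.
\]
Let $\rho\to0$, and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{la:goal}]
Suppose the claim is false. Consider the supremum of $\sum w(B_i)^\beta$ over all disjoint families of charged balls in $B_*$ of radius at most $\frac1k$. It is positive, and for large $k$ it is finite by Proposition~\ref{pr:frame}. Hence one of these charged balls, $B^k$, satisfies
\[
 \sigma(B^k)^\beta\le(1+\tfrac1k)\,w(B^k)^\beta .
\]
Indeed, otherwise every family could be improved by the factor $1+\frac1k$. Normalize at $(B^k,\lambda_k)$, where $\lambda_k:=w(B^k)^{1/(p-1)}\to0$. Then $w_k(B_1)=1=\lim\sigma_k(B_1)$. Lemma~\ref{la:conc} gives a point $x_*\in\overline B_{1/2}$ with $f(x_*)=1$, and $\lim\sigma_k(B_\rho(x_*))=1$ for all $\rho\le\frac12$.

Fix a small $\delta>0$. For each $k$, the radii of the charged balls in $B_1$ with $w_k\ge1-\delta$ have a positive infimum, by \eqref{eq:trivial}. Choose such a ball whose radius $r_k$ is less than twice the infimum, and apply Lemma~\ref{la:conc} to these balls. We obtain points $x_k$ with $B_{r_k/2}(x_k)\subset B_1$ and
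\begin{equation}\label{eq:inner}
 \lim\sigma_k(B_{\rho r_k}(x_k))^\beta\ge(1-\delta)^{\frac\beta{1-\beta}}\ge1-C\delta\qquad\text{for all }\rho\le\tfrac12 .
\end{equation}
Superadditivity forces $\lim x_k=x_*$. For a fixed radius the flux is Lipschitz in the centre, uniformly in $k$. So we can fix $\rho_0<\frac14$ such that $\lim|F_k(B_{\rho_0}(x_k))|$ differs from $1$ by less than $\frac\delta4$. From now on $F_j$ and $\sigma_j$ refer to the normalization at the ball $B_{\rho_0}(x_k)$, with the same $\lambda_k$. All assertions are for $k$ in a set of the ultrafilter.

By Lemma~\ref{la:find} and the choice of $r_k$, we have $|F_j|<1-\delta$ whenever $e^j\rho_0\le r_k/(8K_{1/2})$. Let $J<0$ be the largest index with $\big||F_J|-1\big|>\frac\delta2$. Then $e^{J+1}\rho_0>r_k/(8K_{1/2})$. So the annuli corresponding to $O_J,\dots,O_0$ avoid the ball in \eqref{eq:inner} with $\rho=(1000K_{1/2})^{-1}$. They split into four disjoint families, and hence
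\[
 \sum_{j=J}^0\sigma_j\le\Big(\sum_{j=J}^0\sigma_j^\beta\Big)^{\frac1\beta}\le C\delta^{\frac1\beta}.
\]
If $\delta$ is small, Proposition~\ref{pr:neck} applies; its hypothesis for $j=J$ follows from \eqref{eq:step}. We get $\frac\delta4\le C\delta^{1/\beta}$, with $C$ independent of $\delta$. This is false for small $\delta$.
\end{proof}

\section{The left-hand side}\label{s:left}
\begin{lemma}\label{la:left}
If $\alpha$ and $p-q$ are small enough, then for every ball $B$
\[
 a(B)^{p-1}\aleq\sum_{k\ge0}2^{-2\alpha(p-1)k}\,w(2^kB).
\]
\end{lemma}
\begin{proof}
The equation is not used here. By scaling let $B=B_1$. Put $b:=2\alpha+\frac nq-s$, $\omega:=(1+|x|)^{-b}$ and $f:=\omega|Du|$. H\"older's inequality gives $f\in L^q$, and by homogeneity we may assume $\|f\|_q=1$. Then $a(B)\aleq1$, so we have to bound the sum from below. Let
\[
 \mu:=\omega\,(\HL f)^{\frac{q-p}p},\qquad g:=\mu Du,\qquad h:=\mu^pDu .
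\]
By H\"older's inequality and the maximal theorem, $\|g\|_p^p=\int f^p(\HL f)^{q-p}\approx1$.

Let $\mathbb P:=I-DD^*(-\Delta)^{-s}$. This is a Calder\'on--Zygmund operator with $\mathbb PD=0$; it vanishes if $D=\laps s$. By \cite{CR80}, $[\log\HL f]_{BMO}\le C(n)$, so $[\log\mu]_{BMO}\aleq b+p-q$. By the John--Nirenberg inequality and the $A_p$ theory, $T_\zeta:=\mu^\zeta\mathbb P\mu^{-\zeta}$ is a uniformly bounded holomorphic family of operators on $L^p$ for complex $|\zeta|<c/(b+p-q)$, cf.\ \cite{CRW76}. Cauchy's estimate gives $\|T_{1-p}-T_1\|\le\frac12$ if $b+p-q$ is small. Since $T_1g=0$,
\[
 \Big|\int W\cdot\mathbb Ph\Big|\le\|g\|_p^{p-1}\|T_{1-p}g\|_p\le\tfrac12\|g\|_p^p=\tfrac12\int W\cdot h .
\]
Thus $\varphi:=D^*(-\Delta)^{-s}h$, for which $D\varphi=h-\mathbb Ph$, satisfies $\int W\cdot D\varphi\gtrsim1$.

We have $|h|\le\omega^{p-1}f^{q-p+1}$, so $\|\omega^{1-p}h\|_r\le1$. For small $b$ the weight $\omega^{(1-p)r}$ belongs to $A_r$, and therefore $\|\omega^{1-p}D\varphi\|_r\aleq1$. Moreover, by H\"older's inequality and $r>p$,
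\[
 |\varphi(x)|\aleq\int|x-y|^{s-n}|h(y)|\,dy\aleq(1+|x|)^{s_1-b(p-1)}=(1+|x|)^{-2\alpha(p-1)}.
\]
Decompose $\varphi$ by a dyadic partition of unity. Cover each annulus by boundedly many balls and apply Lemma~\ref{la:comm}. It shows that the $k$-th piece is $C2^{-2\alpha(p-1)k}$ times a test function on $B_{2^k}$. The series converges in $\dot H^{s,p}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:left}]
Apply Lemma~\ref{la:left} to a ball $B''\subset B$ with $a(B'')\ge\frac14\Lambda(B)$. By \eqref{eq:trivial}, $w(2^kB'')\aleq2^{\alpha(p-1)k}\Lambda(B)^{p-1}$. So the terms with $k>k_0$ can be absorbed, for a fixed $k_0\ge1$. For some $k\le k_0$ the ball $B'=2^kB''$ then satisfies $w(B')\gtrsim\Lambda(B)^{p-1}\gtrsim\Lambda(B')^{p-1}$. Take $K=2^{k_0}$.
\end{proof}

\section{The right-hand side I: normal part}\label{s:normal}
From now on $v$ is a normalized map. Since $Du\not\equiv0$, we have $\Lambda(B_\rho(x))\gtrsim\min\{1,\rho\}^\alpha$ for the original map and $x\in B_*$. Hence
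\begin{equation}\label{eq:far}
 v\in\cM\quad\text{a.e.\ in }B_{R_0},\qquad R_0:=c\lambda^{-1/\alpha}.
\end{equation}
Let $\HL_0f:=(\HL|f|^{q_0})^{1/q_0}$ and
\[
 b_f(x,\rho):=\rho^s\Big(\fint_{B_\rho(x)}|Df|^{q_0}\Big)^{\frac1{q_0}},\qquad G:=1+\HL_0(1_{B_1}Dv),\qquad y_0:=\pi((v)_{B_1}).
\]
By \eqref{eq:norm}, Lemma~\ref{la:poincare} and the maximal theorem, $y_0\in\cM$ and $\|v-y_0\|_{r,B_1}\aleq1$, and for a.e.\ $x\in B_{3/4}$
\begin{equation}\label{eq:G}
\begin{gathered}
 b_v(x,\rho)\aleq\min\{G(x)\rho^s,1+\rho^\alpha\},\qquad|v(x)-y_0|\aleq G(x),\\
 \|G\|_{q,B_\rho(x)}\aleq\rho^{\frac nq-s}\quad(\rho\le2).
\end{gathered}
\end{equation}
Fix $C_1$ so large that \eqref{eq:norm} implies $m(B_\rho(x))\le C_1\rho^\alpha$ for all $x\in B_1$ and $\rho\ge\frac1{200K}$. A point $x\in\overline B_{3/4}$ is \emph{good} if this inequality holds for all dyadic $\rho>0$. At a.e.\ good point, $b_v(x,\rho)\aleq\rho^\alpha$ and $|v(x)-y_0|\aleq1$. Pointwise estimates below hold a.e.\ in $B_{3/4}$.

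\begin{lemma}\label{la:normal}
We have $|\Pi^\perp(v)Dv|\aleq\lambda G$, and $|\Pi^\perp(v)Dv|\aleq\lambda G^{1-\kappa}$ at good points. Moreover,
\begin{equation}\label{eq:normal}
 |\Pi^\perp(v)W|\aleq\lambda^{p_0}G^{p-1},\qquad\int_{\R^n}\frac{|\Pi^\perp(y_0)W|}{(1+|x|)^{n+s}}\aleq\lambda^{p_0}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{la:chain} at $x_0$ to $f=v-v_0$, where $v_0=v(x_0)$, and to
\[
 \Phi(y)=\lambda^{-1}\big(\pi(v_0+y)-v_0-\Pi(v_0)y\big).
\]
It shows that $D\pi(v)-\Pi(v)Dv$ is $O(\lambda G)$, and $O(\lambda G^{1-\kappa})$ at good points. Next, $v-\pi(v)$ vanishes in $B_{R_0}$ and is $O(|v-y_0|)$ everywhere. So $|D(v-\pi(v))|\aleq R_0^{\alpha-s}\aleq\lambda$ in $B_1$. This proves the first two claims.

The pointwise bound in \eqref{eq:normal} follows from $|\Pi^\perp W|\le|Dv|^{p-1-p_0}|\Pi^\perp Dv|^{p_0}$. Together with $\|\Pi(v)-\Pi(y_0)\|_{r,B_1}\aleq\lambda$ it gives $\|\Pi^\perp(y_0)W\|_{1,B_{3/4}}\aleq\lambda^{p_0}$. Apply this to the map normalized at $(RB,R^\alpha\lambda)$, $R\ge1$. In the present units its base point is within $CR^\alpha$ of $y_0$. Thus
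\[
 \|\Pi^\perp(y_0)W\|_{1,B_{3R/4}}\aleq R^{s+\alpha(p-1)}(R^\alpha\lambda)^{p_0};
\]
if $R^\alpha\lambda>\lambda_0$ this is trivial. Now sum over dyadic $R$.
\end{proof}

\begin{lemma}\label{la:product}
Let $\supp\varphi\subset B_{5/8}$, $\|\varphi\|_\infty+\|D\varphi\|_r\aleq1$, and $G_\varphi:=\HL_0D\varphi$. Then
\[
 |D(\Pi(v)\varphi)-\Pi(v)D\varphi|\aleq\lambda
 \begin{cases}
 G|\varphi|+G^{p/r}+G_\varphi&\text{a.e.},\\
 |Dv||\varphi|+G^{1-\kappa}+G_\varphi&\text{at good points}.
 \end{cases}
\]
If $\psi\in C_c^\infty(B_{5/8})$ has bounded derivatives, and so has $\gamma-y_0$ near $\supp\psi$, then $|D(\psi\,\Pi(v)(v-\gamma))|\aleq G$.
\end{lemma}
\begin{proof}
By Lemma~\ref{la:chain}, $|D\Pi(v)|\aleq\lambda G$, and $|D\Pi(v)|\aleq\lambda(|Dv|+G^{1-\kappa})$ at good points. So for the first claim we have to estimate
\[
 H:=D\big[(\Pi(v)-\Pi(v_0))(\varphi-\varphi(x_0))\big](x_0),\qquad v_0=v(x_0).
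\]
Let $\vartheta=0$ in the first case and $\vartheta=\alpha$ in the second. Put $\tau:=G(x_0)^{-1/(s-\vartheta)}\le1$ and $t:=\tau^sG_\varphi(x_0)$. Since $b_\varphi(x_0,\rho)\aleq\min\{G_\varphi(x_0)\rho^s,\rho^{s_1},1\}$, we have
\[
 b_\varphi(x_0,\tau\rho)\aleq\ell\min\{\rho^s,\rho^\theta\},\qquad\ell:=t+\min\{\tau^{s_1},t^{\theta/s}\}.
\]
Apply Lemma~\ref{la:point} to
\begin{gather*}
 f=\big(\tau^{-\vartheta}(v(x_0+\tau\cdot)-v_0),\ \ell^{-1}(\varphi(x_0+\tau\cdot)-\varphi(x_0))\big),\\
 \Phi(y_1,y_2)=\lambda^{-1}\tau^{-\vartheta}\big(\Pi(v_0+\tau^\vartheta y_1)-\Pi(v_0)\big)y_2 .
\end{gather*}
It gives $|H|\aleq\lambda\tau^{\vartheta-s}\ell$. For $\vartheta=0$ use $\ell\le t+\tau^{s_1}$. For $\vartheta=\alpha$ use $\ell\aleq t\tau^{-\alpha}+\tau^{\alpha\theta/s}$. This gives the two bounds.

For the last claim let $\Phi(x,y)=\psi(x)\Pi(y)(y-\gamma(x))$. By \eqref{eq:norm}, $\partial_y\Phi$ has bounded derivatives. Apply Lemma~\ref{la:chain} to $\Phi(x,v_0+y)-\Phi(x,v_0)$, and note that $|D\Phi(\cdot,v_0)|\aleq1+|v_0-y_0|\aleq G(x_0)$.
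\end{proof}

\section{The right-hand side II: tangential part}\label{s:tangential}
Let $\cE:=1+\int_{B_1}|Dv|^p$, so that $\|G\|_{p,B_1}^p\aleq\cE$. Fix an integer $M\ge s+1$. The operators $S_j$ and $\Delta_j$ are those of Appendix~\ref{s:basic}. We make a test function tangential by projecting it once on each scale.

\begin{lemma}\label{la:frame}
If $\supp\varphi\subset B_{5/8}$ and $\|\varphi\|_{C^M}\le1$, then $|\int W\cdot D\varphi|\aleq\lambda^{p_0}(1+\lambda\cE)$.
\end{lemma}
\begin{proof}
In $B_1$, for $j,k\ge1$, we have $\operatorname{dist}(S_jv,\cM)\aleq1$ and $|\nabla^kS_jv|\aleq2^{jk}$. Thus $P_0:=\Pi(y_0)$ and $P_j:=\Pi(\pi(S_jv))$, $j\ge1$, are orthogonal projections. Define
\[
 \varphi_0:=P_0\varphi,\qquad\varphi_j:=P_j\varphi_{j-1},\qquad g_j:=\varphi_j-\varphi_{j-1}=(P_j-P_{j-1})\varphi_{j-1}.
\]
Then $|\varphi_j|\le1$ and $P_jg_j=0$. Since projections have norm at most one,
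\[
 \|\nabla^k\varphi_j\|_\infty\le\|\nabla^k\varphi_{j-1}\|_\infty+C\sum_{l<k}2^{j(k-l)}\|\nabla^l\varphi_{j-1}\|_\infty .
\]
Induction on $k\le M$ gives $|\nabla^k\varphi_j|\aleq2^{jk}$. Hence
\begin{equation}\label{eq:gj}
 |\nabla^kg_j|\aleq\lambda2^{jk}m_j,\qquad m_1:=1_{B_{5/8}},\quad m_j:=1_{B_{5/8}}\sum_{l\le M}2^{-jl}|\nabla^l\Delta_jv|\quad(j\ge2).
\end{equation}
By \eqref{eq:LP}, $\|m_j\|_1\aleq2^{-js}$. So $V:=\sum_{j\ge1}g_j$ satisfies $\|V\|_1\aleq\lambda$, and $\varphi_0+V=\lim\varphi_j$ is bounded and tangential.

The part of $Dv$ outside $B_1$ contributes $O(2^{-j(s+1)})$ to $m_j$. The Littlewood--Paley inequality therefore gives $\|(\sum_j2^{2js}m_j^2)^{1/2}\|_p\aleq\cE^{1/p}$. By \eqref{eq:gj}, $|\Delta_lg_j|\aleq\lambda\min\{1,2^{(j-l)M}\}\HL m_j$. By the Fefferman--Stein inequality, $\sum g_j$ converges in $H^{s,p}$ and
\begin{equation}\label{eq:DV}
 \|DV\|_p\aleq\lambda\cE^{1/p}.
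\end{equation}
We claim that the tangential part of $DV$ is smaller:
\begin{equation}\label{eq:PDV}
 |\Pi(v)DV|\aleq\lambda^2G\qquad\text{a.e.\ in }B_{3/4}.
\end{equation}
Fix $x$ and let $\tau:=G(x)^{-1/s}\le1$. For $y\in B_1$ and $i\in\Z$, \eqref{eq:LP} bounds $2^{-ik}|\nabla^k\Delta_iv(y)|$ both by $C(1+2^{-i\alpha})$ and by $C(2^i\tau)^{-s}(1+2^i|y-x|)^n$. Use the first bound for $i<0$, recalling $\alpha\le\theta/p$, and a geometric mean of the two for $i\ge0$. This gives
\[
 2^{-ik}|\nabla^k\Delta_iv(y)|\aleq(2^i\tau)^{-\theta/p}(1+2^i|y-x|)^\theta .
\]
In particular $|\Delta_iv(y)-\Delta_iv(x)|\aleq(2^i\tau)^{-\theta/p}(2^i|y-x|)^\theta$. We write
\[
 S_jv(y)-v(x)=\sum_{i\le j}(\Delta_iv(y)-\Delta_iv(x))-\sum_{i>j}\Delta_iv(x)
\]
and sum the geometric series. For $j\ge1$ and $0\le k\le M$ we obtain
\begin{equation}\label{eq:Pj}
 2^{-jk}\big|\nabla_y^k\big(P_j(y)-\Pi(v(x))\big)\big|\aleq\lambda(2^j\tau)^{-\theta/p}(1+2^j|y-x|)^\theta .
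\end{equation}
Also, by \eqref{eq:LP}, for $\rho\ge2^{-j}$,
\begin{equation}\label{eq:mj}
 \sup_{B_{2^{-j}}(x)}m_j+\fint_{B_\rho(x)}m_j\aleq\min\{1,(2^j\tau)^{-s}\}.
\end{equation}
Since $P_jg_j=0$, we have $\Pi(v(x))Dg_j=Dh_j$ with $h_j:=(\Pi(v(x))-P_j)g_j$. By \eqref{eq:gj}, \eqref{eq:Pj}, \eqref{eq:mj} and $\theta<s$,
\begin{align*}
 |Dh_j(x)|&\aleq2^{js}\sum_{k\le M}2^{-jk}\sup_{B_{2^{-j}}(x)}|\nabla^kh_j|+\int_{|y-x|>2^{-j-1}}\frac{|h_j(y)|\,dy}{|y-x|^{n+s}}\\
 &\aleq\lambda^2\,2^{js}(2^j\tau)^{-\theta/p}\min\{1,(2^j\tau)^{-s}\}.
\end{align*}
The sum over $j$ is $O(\lambda^2\tau^{-s})$, which is \eqref{eq:PDV}.

Now \eqref{eq:EL} for $\varphi_0+V$ gives
\[
 \int W\cdot D\varphi=\int\Pi^\perp(y_0)W\cdot D\varphi-\int W\cdot DV.
\]
The first term is $O(\lambda^{p_0})$ by \eqref{eq:normal}. In the second, the complement of $B_{3/4}$ contributes $O(\|V\|_1)=O(\lambda)$. In $B_{3/4}$ we use $|W\cdot DV|\le|\Pi^\perp(v)W||DV|+|W||\Pi(v)DV|$. By \eqref{eq:normal}, \eqref{eq:DV} and \eqref{eq:PDV} this contributes $O(\lambda^{1+p_0}\cE)$.
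\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:frame}]
Normalize at $(B,\lambda)$ with $\lambda=\Lambda(B)$. First let $\varphi$ be as in Lemma~\ref{la:product}. By \eqref{eq:EL}, $\int W\cdot D\varphi=\int W\cdot D(\Pi^\perp(v)\varphi)$. Use Lemmas~\ref{la:normal} and~\ref{la:product} in $B_{3/4}$, and \eqref{eq:kernel} outside. This gives
\[
 \Big|\int W\cdot D\varphi\Big|\aleq\lambda^{p_0}+\lambda\cE^{1/r}+(1+\lambda\cE)\|\varphi\|_\infty\aleq(\lambda^{p_0}+\lambda^{1/r'}+\|\varphi\|_\infty)(1+\lambda\cE).
\]
Now let $\varphi$ be a test function on $B_1$, and let $\varphi_h$ be its mollification at the scale $h=\lambda^{p_0/(2M)}$. Then $\|\varphi_h\|_{C^M}\aleq\lambda^{-p_0/2}$ and $\|\varphi-\varphi_h\|_\infty\aleq h^{s_1}$. Apply Lemma~\ref{la:frame} to $\varphi_h$ and the last estimate to $\varphi-\varphi_h$. We get $w(B_1)\aleq\lambda^\eps(1+\lambda\cE)$ for a fixed $\eps\in(0,p-1)$. In terms of $u$,
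\[
 w(B)\aleq\Lambda(B)^\eps\Big(\Lambda(B)^{p-1}+\int_B|Du|^p\Big).
\]
If $B$ is small and charged, the first term is absorbed. The claim follows with $\beta=1-\frac\eps{p-1}$.
\end{proof}

\section{Cutting out the charged balls}\label{s:cut}
Let $(X,O)$ be either $(\overline B_{3/4},B_1)$ or $(\{\frac1{20}\le|x|\le\frac34\},O_0)$.

\begin{lemma}\label{la:cut}
Let $\sigma:=\sigma(O)\le1$. There is a measurable $\zeta:\R^n\to[0,1]$, equal to $1$ outside $O$, such that all points of $X\cap\{\zeta>0\}$ are good and
\begin{equation}\label{eq:bad}
 \big\|1+|Dv|\big\|_{q,\{\zeta<1\}}^{p-1}+\int_{\{\zeta<1\}}(1+|Dv|)^q\aleq\sigma .
\end{equation}
Moreover, if $V=\Pi(v)\varphi$ or $V=\psi\,\Pi(v)(v-\gamma)$ is as in Lemma~\ref{la:product}, then
\begin{equation}\label{eq:cutEL}
 \Big|\int\zeta\,W\cdot DV\Big|\aleq\sigma .
\end{equation}
\end{lemma}
\begin{proof}
For each $x\in X$ which is not good, let $\rho(x)<\frac1{200K}$ be the largest dyadic $\rho$ with $m(B_\rho(x))>C_1\rho^\alpha$. For each dyadic $\rho$ choose a maximal $\rho$-separated subset of $\{x:\rho(x)=\rho\}$, and let $N_\rho$ be its cardinality. List the resulting balls $B^i=B_{\rho_i}(x_i)$ in order of nonincreasing radius. They cover all points of $X$ which are not good.

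By \eqref{eq:stop} and Proposition~\ref{pr:left}, $\Lambda(B^i)\approx\rho_i^\alpha$, and $KB^i\subset O$ contains a charged ball with $w\gtrsim\rho_i^{\alpha(p-1)}$. Among the balls $KB^i$ of a given radius, a fixed proportion is disjoint. So $N_\rho\,\rho^{\alpha(p-1)\beta}\aleq\sigma^\beta$. In particular $N_\rho=0$ unless $\rho^{\alpha(p-1)}\aleq\sigma$. Since $\beta<1$,
\begin{equation}\label{eq:count}
 \sum_i\rho_i^{\alpha(p-1)}\aleq\sigma^\beta\sum_{\rho:\,N_\rho\ge1}\rho^{\alpha(p-1)(1-\beta)}\aleq\sigma .
\end{equation}
Let $\eta^i$ be a standard cutoff, equal to $1$ on $B^i$ and supported in $2B^i$. Put
\[
 \psi_i:=\eta^i\prod_{l<i}(1-\eta^l),\qquad\zeta:=1-\sum_i\psi_i=\prod_i(1-\eta^i).
\]
The balls of each dyadic radius have bounded overlap, so $\sum_{l\le i}|\nabla^k\eta^l|\aleq\rho_i^{-k}$ for $k\ge1$. Hence $|\nabla^k\psi_i|\aleq\rho_i^{-k}$. We also have $\|(1+|Dv|)^{p-1}\|_{r',2B^i}\aleq\rho_i^{\alpha(p-1)}$. With \eqref{eq:count} this bounds the first term in \eqref{eq:bad}. The second term is the $r'$-th power of the first.

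Now test \eqref{eq:EL} with $(1-\sum_{i\le I}\psi_i)V$ and let $I\to\infty$. Since $W\cdot DV\in L^1$,
\[
 \Big|\int\zeta\,W\cdot DV\Big|\le\sum_i\Big|\int W\cdot[D,\psi_i]V\Big| .
\]
By Lemma~\ref{la:product} and \eqref{eq:G}, and by \eqref{eq:kernel} outside $B_{3/4}$, we have $\|DV\|_{q,4B^i}\aleq\rho_i^{n/q-s}$. For $\rho\ge\rho_i$, the mean oscillation of $v$ on $B_\rho(x_i)$ is $O(\rho^\alpha)$. Telescoping gives $\fint_{B_\rho(x_i)}|V|\aleq1$ for these $\rho$. So Lemma~\ref{la:comm}, rescaled to $2B^i$, yields
\[
 \Big|\int W\cdot[D,\psi_i]V\Big|\aleq\Lambda(B^i)^{p-1}\aleq\rho_i^{\alpha(p-1)},
\]
and \eqref{eq:cutEL} follows from \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:cut}]
Normalize with $\lambda=\Lambda(B)$. By \eqref{eq:trivial} we may assume $\sigma=\sigma(B_1)\le1$. Take $\zeta$ for $(\overline B_{3/4},B_1)$, and a nonnegative $\psi\in C_c^\infty(B_{5/8})$ with $\psi=1$ on $B_{1/2}$. For $V=\psi\,\Pi(v)(v-y_0)$, Lemmas~\ref{la:chain} and~\ref{la:normal} give
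\[
 DV=\psi Dv+O(\lambda\psi|Dv|+G^{1-\kappa})
\]
at good points. Since $|W|G^{1-\kappa}\le G^q$, \eqref{eq:cutEL} and \eqref{eq:kernel} imply $\int\zeta\psi|Dv|^p\aleq1$.

Let $\varphi$ be a test function on $B_1$. By \eqref{eq:bad} and \eqref{eq:cutEL},
\[
 \int W\cdot D\varphi=\int\zeta\,W\cdot D(\Pi^\perp(v)\varphi)+O(\sigma).
\]
By Lemmas~\ref{la:normal} and~\ref{la:product}, the ball $B_{3/4}$ contributes at most a constant times
\[
 \lambda^{p_0}+\lambda\int_{B_{3/4}}\zeta|W|\big(\psi|Dv|+G^{1-\kappa}+G_\varphi\big)\aleq\lambda^{p_0}.
\]
Outside $B_{3/4}$ we use $\|(\Pi(v)-\Pi(y_0))\varphi\|_1\aleq\lambda$, \eqref{eq:kernel} and \eqref{eq:normal}, and again get $O(\lambda^{p_0})$.
\end{proof}

\section{Conservation of the flux along a neck}\label{s:neck}
\subsection*{Radial maps}
Let $t=\log|x|$ and $d\nu=|x|^{-n}dx$. We identify a function $g(t)$ with $g(\log|x|)$, and denote by $\bar f(t)$ the spherical mean of $f$. Let $Q$ be convolution in $t$ with an even, smooth probability density supported in $[-1,1]$.

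Put $(\iota,\omega)=(1,x/|x|)$ if $D=\nabla^s$, and $(\iota,\omega)=(0,-1)$ if $D=\laps s$. The formula for the Fourier transform of $|x|^a$ gives
\[
 D|x|^a=a\,k(a)\,|x|^{a-s}\omega,\qquad k(a)=2^{s-1}\frac{\Gamma(\frac{n+a}2)\,\Gamma(\frac{s+\iota-a}2)}{\Gamma(1-\frac a2)\,\Gamma(\frac{n+\iota-s+a}2)} .
\]
The function $k$ is holomorphic for $|\operatorname{Re}a|<\min\{1,s\}$ and has no zeros on the imaginary axis. By Stirling's formula, $k(i\tau)$ is an elliptic symbol of order $s-1$. Let $\cK$ be the corresponding Fourier multiplier on $\R$. Its kernel and the derivatives of its kernel are $O(e^{-5\theta|t|})$ for $|t|\ge1$. By Fourier inversion and approximation,
\[
 Dg=|x|^{-s}\,\cK g'\otimes\omega
\]
whenever $g'$ has bounded derivatives.

Call a curve $\gamma:\R\to\cM$ \emph{regular} if $\gamma'$ has bounded derivatives and $|\cK\gamma'|\gtrsim1$. For such a curve set
\[
 W_\gamma:=A(D\gamma),\qquad\cL\gamma:=-(\cK^*A(\cK\gamma'))',\qquad P:=\Pi(\gamma).
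\]
By rotation invariance, $\int W_\gamma\cdot Df=\int\cL\gamma\cdot f\,d\nu$ for all $f\in H^{s,p}$ supported in an annulus, radial or not. Let $F_j^\gamma$ be the flux of $\gamma$. If $\gamma'\equiv\xi$, then $\int\cK\eta_j'\,dt=-k(0)$ gives
\begin{equation}\label{eq:logflux}
 F_j^\gamma=-c_*A(\xi),\qquad c_*:=|\mathbb S^{n-1}|\,|k(0)|^p .
\end{equation}

\subsection*{Comparison with a regular curve}
Let $z:=v-\gamma$, $Z:=|x|^s|Dz|$, $z_j:=(z)_{B_{e^j}}$, and $\Psi_l(y):=y^2(1+y)^{l-2}$ for $l\in\{q,p\}$. Define
\[
 d_j:=\int\chi_j\Psi_q(Z)\,d\nu,\qquad\hat d_j:=\sum_{i\in\Z}e^{-\theta|i-j|}d_i,\qquad\eps_j^2:=\hat d_j+\int\chi_j|Q\bar z|^2\,d\nu .
\]
Let $j\le0$. Then $v(e^j\cdot)$ is again normalized, and $\hat d_j\aleq1$ because $\alpha\max\{2,q\}<\theta$. The $L^{q_0}(\chi_i\,d\nu)$-norm of $Z$ is at most $C(d_i^{1/2}+d_i)\aleq\hat d_j^{1/2}e^{\theta|i-j|}$. Summing over annuli, with $\theta<\frac n{q_0}-s$, and using Lemma~\ref{la:poincare}, we get for all $i\in\Z$
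\begin{equation}\label{eq:z}
 b_z(0,e^i)+\|z-z_j\|_{L^2(\chi_id\nu)}\aleq\hat d_j^{1/2}e^{\theta|i-j|},\qquad|z_j|\aleq\eps_j .
\end{equation}
Since $|W-W_\gamma|\aleq|x|^{s-n}Z(1+Z)^{p-2}$, we have in the same way
\begin{equation}\label{eq:Wtail}
 \int\frac{|W-W_\gamma|}{(1+|x|)^{n+s}}\aleq\hat d_0^{1/2},\qquad|F_j-F_j^\gamma|\aleq\hat d_j^{1/2}.
\end{equation}
The boundary terms below are $T_j:=\int(W-W_\gamma)\cdot[D,\eta_j]z$. For some $c'\in(0,\frac12]$ they satisfy
\begin{equation}\label{eq:T}
 |T_j|\aleq\hat d_j^{\,c'}+|z_j|\,|F_j-F_j^\gamma| .
\end{equation}
Indeed, let $j=0$. The constant $z_0$ contributes $z_0\cdot(F_0-F_0^\gamma)$. For $z-z_0$ we use Lemma~\ref{la:comm} and \eqref{eq:z}. Here $\|Dz\|_{q,B_2}$ is bounded by a positive power of $\hat d_0$, because $n-sq>0$ and $d_i\aleq\min\{1,e^{\theta|i|}\hat d_0\}$ for $i\le4$.

If $\sigma_j\le1$, let $\zeta_j$ be the function of Lemma~\ref{la:cut} for the annulus $O_j$, and put
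\[
 d_j^*:=\int\zeta_j\chi_j\Psi_p(Z)\,d\nu<\infty .
\]

\begin{lemma}\label{la:two}
Let $\gamma$ be regular, $j_1<j_2\le0$ and $\chi:=\eta_{j_2}-\eta_{j_1}$. Assume $\sigma_j\le1$ and $\eps_j\le L$ for $j_1<j\le j_2$, and let $\sum$ run over these $j$. Then, with $c>0$ independent of $L$,
\begin{equation}\label{eq:energy}
 c\sum(d_j+d_j^*)+\int\chi\,\cL\gamma\cdot z\,d\nu\le T_{j_1}-T_{j_2}+C_L\sum\big(\sigma_j+\lambda(\eps_j^2+d_j^*)\big),
\end{equation}
and
\begin{equation}\label{eq:poho}
 \Big|\int\big(W_\gamma+A'(D\gamma)Dz\big)\cdot D(\chi\gamma')+\int\chi\,\cL\gamma\cdot P'z\,d\nu\Big|\le C_L\sum(\sigma_j+\eps_j^2+d_j^*).
\end{equation}
\end{lemma}
\begin{proof}
Both estimates follow by summing their versions for a single $\chi_j$. By scaling we may take $\chi=\chi_0$, and we write $\zeta=\zeta_0$. Implicit constants may depend on $L$.

We first show that, if $\Gamma_1(x)$ and $\Gamma_2(x,y)$ have bounded derivatives for $x$ near $\supp\chi$, then
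\begin{equation}\label{eq:quad}
 \int\zeta\,|W-W_\gamma|\,|D(\chi\Gamma_1z)|+\int\zeta\,|W|\,\big|D\big(\chi\Gamma_2(\cdot,z)[z,z]\big)\big|\aleq\eps_0^2+d_0^* .
\end{equation}
Outside $X=\{\frac1{20}\le|x|\le\frac34\}$ this follows from \eqref{eq:kernel}, \eqref{eq:z} and \eqref{eq:Wtail}. In $X$ let $g:=\eps_0+\HL_0(1_{O_0}Dz)$. Since $q_0<\min\{2,q\}$, Marcinkiewicz interpolation gives $\int_X\Psi_q(g)\aleq\eps_0^2$. At good points of $X$, $z$ satisfies the hypotheses of Lemma~\ref{la:chain} with $\vartheta=\alpha$, by \eqref{eq:z} and Lemma~\ref{la:poincare}. So at these points
\begin{align*}
 |D(\chi\Gamma_1z)|&\aleq\chi Z+\min\{g,g^{1-\kappa}\},\\
 |D(\chi\Gamma_2[z,z])|&\aleq\chi Z\min\{1,g\}+\min\{g^2,g^{1-\kappa}\}.
\end{align*}
In $X$ we have $Z\aleq g$, $|W|\aleq(1+Z)^{p-1}$ and $|W-W_\gamma|\aleq Z(1+Z)^{p-2}$. As $p-\kappa\le q$, both integrands in \eqref{eq:quad} are at most $C(\zeta\chi\Psi_p(Z)+\Psi_q(g))$ there. This proves \eqref{eq:quad}.

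Since $v$ and $\gamma$ take values in $\cM$, Taylor's formula for $\pi$ gives
\begin{equation}\label{eq:taylor}
 \Pi(v)z=z+\lambda\Gamma_2[z,z],\qquad\Pi(v)\gamma'=\gamma'+P'z+\tilde\Gamma_2[z,z],\qquad|z-Pz|\aleq\lambda|z|^2,
\end{equation}
with $\Gamma_2,\tilde\Gamma_2$ as above. Apply \eqref{eq:cutEL} to $V=\chi\Pi(v)z$. By \eqref{eq:quad},
\[
 \int\zeta\,W\cdot D(\chi z)\aleq\sigma_0+\lambda(\eps_0^2+d_0^*).
\]
The left-hand side equals
\[
 \int\zeta\chi(W-W_\gamma)\cdot Dz+\int\zeta(W-W_\gamma)\cdot[D,\chi]z+\int\zeta\,W_\gamma\cdot D(\chi z).
\]
By the monotonicity of $A$ and $|\cK\gamma'|\approx1$, the first term is at least $cd_0^*$. By \eqref{eq:bad}, $d_0\le d_0^*+C\sigma_0$. By \eqref{eq:bad} and Lemma~\ref{la:comm}, we may drop $\zeta$ from the other two terms at the cost $O(\sigma_0)$. This gives \eqref{eq:energy}.

Next apply \eqref{eq:cutEL} to $V=\Pi(v)\chi\gamma'$. Using \eqref{eq:taylor} and \eqref{eq:quad}, and dropping $\zeta$ as before, we get
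\[
 \Big|\int W\cdot D(\chi\gamma')+\int W_\gamma\cdot D(\chi P'z)\Big|\aleq\sigma_0+\eps_0^2+d_0^* .
\]
Finally, $|\cK\gamma'|\approx1$ and $q\ge\max\{1,p-1\}$ imply
\[
 |W-W_\gamma-A'(D\gamma)Dz|\aleq|x|^{s-n}\Psi_q(Z).
\]
The integral of this against $|D(\chi\gamma')|\aleq(1+|x|)^{-n-s}$ is $O(\hat d_0)$. This proves \eqref{eq:poho}.
\end{proof}

On a bounded number of scales, a neck is close to a geodesic.

\begin{lemma}\label{la:geodesic}
Consider a sequence of maps normalized at balls in $B_*$, with $\lambda\to0$, and indices $j_0\to-\infty$. Assume that $\sigma_{j_0+i}\to0$ for each $i\in\Z$, and that $F_{j_0}\to-c_*A(\xi)$ with $\xi\ne0$. Then there are geodesics $g$ of $\cM$ such that $g'(j_0)\to\xi$ and $(\bar v-g)(j_0+\cdot)\to0$ in $L^1_{loc}(\R)$.
\end{lemma}
\begin{proof}
Rescale so that $j_0=0$. The estimates above are then eventually available for each fixed $j\in\Z$. By \eqref{eq:normal}, $\Pi^\perp(y_0)\xi\to0$. Let $\gamma$ be the geodesic with $\gamma(0)=y_0$ and $\gamma'(0)=\Pi(y_0)\xi$. Its derivatives of order at least two are $O(\lambda)$. So $\gamma$ is regular, and $\cL\gamma\to0$ uniformly. For each fixed $j$, $\eps_j$ stays bounded, and $F_j-F_j^\gamma\to0$ by \eqref{eq:step} and \eqref{eq:logflux}.

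Take any subsequence along which all $d_j$ converge, and denote the limits by $d_j^\infty$. By dominated convergence, \eqref{eq:energy} and \eqref{eq:T} give
\[
 \sum_{j_1<j\le j_2}d_j^\infty\aleq(\hat d_{j_1}^\infty)^{c'}+(\hat d_{j_2}^\infty)^{c'}\aleq1,
\]
with constants independent of $j_1,j_2$. Hence $d^\infty\in\ell^1(\Z)$, so $\hat d_j^\infty\to0$ as $|j|\to\infty$. The same inequality now gives $d^\infty=0$.

By \eqref{eq:z}, $z-z_0\to0$ in $L^2_{loc}(\R^n\setminus\{0\})$. By \eqref{eq:taylor}, $\Pi^\perp(y_0)z_0\to0$. So we can take the geodesic $g$ with $g(0)=\pi(y_0+z_0)$ and $g'(0)=\Pi(g(0))\xi$.
\end{proof}

On a long neck no single geodesic is close enough. We use instead the solution of a penalized radial equation. Let $\xi_0:=c_*^{-1/(p-1)}$.

\begin{lemma}\label{la:curve}
There is $\eps>0$ with the following property. Let $\lambda\le\eps$. Assume that on each interval of length $10$, the map $\tilde v:\R\to\R^N$ is within $\eps$ in $L^1$ of some geodesic of $\cM$ of speed $\xi_0$. Then there is a regular curve $\gamma$ with $|Q(\tilde v-\gamma)|\aleq1$ and
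\[
 P\,\cL\gamma=P\,Q^2(\tilde v-\gamma)\qquad\text{on }\R .
\]
\end{lemma}
\begin{proof}
Let $\gamma_0:=\pi(Q\tilde v)$. Then $|\gamma_0'|=\xi_0+O(\eps)$, and $\gamma_0''$ and $Q(\tilde v-\gamma_0)$ are $O(\eps)$ in every $C^l(\R)$. Let $d=\dim\cN$. Choose linear isometries $U(t):\R^d\to T_{\gamma_0(t)}\cM$ whose first column is $\gamma_0'/|\gamma_0'|$, and whose other columns are parallel in the bundle $T_{\gamma_0}\cM\cap(\gamma_0')^\perp$. Then $U'=O(\eps)$ in every $C^l$. For $y:\R\to\R^d$ put $\gamma_y:=\pi(\gamma_0+Uy)$ and
\[
 \mathcal G(y):=U^T\Pi(\gamma_y)\big(\cL\gamma_y+Q^2(\gamma_y-\tilde v)\big).
\]
We work in the H\"older--Zygmund spaces $\mathcal C^l(\R)$, with $l$ large and fixed. We have $\cK\gamma_0'=k(0)\gamma_0'+O(\eps)$. So for $y$ in a fixed small ball of $\mathcal C^{l+2s}$, $\cK\gamma_y'$ stays away from $0$, in the region where $A$ is smooth. On this ball $\mathcal G$ is a $C^2$ map into $\mathcal C^l$, with uniform bounds, and $\mathcal G(0)=O(\eps)$.

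The commutators of $U$ with $\cK\partial_t$, $\partial_t\cK^*$ and $Q$ have norm $O(\eps)$ between the relevant spaces. Hence $\mathcal G'(0)$ differs by $O(\eps)$ from the Fourier multiplier with symbol
\[
 |k(0)\xi_0|^{p-2}\,\tau^2|k(i\tau)|^2\operatorname{diag}(p-1,1,\dots,1)+\widehat Q(\tau)^2I .
\]
This symbol is positive definite for all $\tau\in\R$, and elliptic of order $2s$. The multiplier is therefore an isomorphism $\mathcal C^{l+2s}\to\mathcal C^l$, and it does not depend on $\eps$, $\lambda$ or $\tilde v$. For small $\eps$ the contraction principle gives a zero $y=O(\eps)$ of $\mathcal G$. Since $U^T$ is injective on $T_{\gamma_y}\cM$, the curve $\gamma=\gamma_y$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:neck}]
Let $\sigma:=\sum_{j=J}^0\sigma_j$ and $\ell:=\lfloor\log\frac1\lambda\rfloor$. By \eqref{eq:step}, over at most $10\ell$ consecutive indices the flux changes by at most $C\sigma+o(1)$. So we may assume $|J|>10\ell$. It then suffices to compare $|F_{j_1}|$ and $|F_{j_2}|$ for some
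\begin{equation}\label{eq:ends}
 j_1\in[J+2\ell,J+3\ell],\qquad j_2\in[-3\ell,-2\ell].
\end{equation}

\emph{Step 1: the comparison curve.} Let $I:=[J+\ell,-\ell]$, and take $\eps$ from Lemma~\ref{la:curve}. If $\delta_0$ and $\lambda$ are small, then for each integer $j\in I$ there is a geodesic $g_j$ of speed $\xi_0$ with $\|\bar v-g_j\|_{1,(j-20,j+20)}\le\eps$. Otherwise a sequence of counterexamples with $\delta_0,\lambda\to0$ would contradict Lemma~\ref{la:geodesic}. This fixes $\delta_0\le\frac12$.

Let $\tilde v$ equal $\bar v$ on $I$, $g_{J+\ell}$ to the left of $I$, and $g_{-\ell}$ to the right. Let $\gamma$ be given by Lemma~\ref{la:curve}. On $I':=[J+\ell+10,-\ell-10]$ we have $\eps_j\aleq1$. For $j_1<j_2$ in $I'$,
\begin{equation}\label{eq:h}
 h:=P\,\cL\gamma=P\,Q^2\bar z\qquad\text{near }\supp\chi .
\end{equation}

\emph{Step 2: the energy estimate.} Use \eqref{eq:h}, the last estimate in \eqref{eq:taylor}, \eqref{eq:z} and the symmetry of $Q$. They give
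\[
 \int\chi\,\cL\gamma\cdot z\,d\nu=\int\chi|Q\bar z|^2d\nu+O\Big(\lambda\sum\eps_j^2+\eps_{j_1}^2+\eps_{j_2}^2\Big).
\]
Also $\sum\hat d_j\aleq\sum d_j+\hat d_{j_1}+\hat d_{j_2}$. Insert both into \eqref{eq:energy}, use \eqref{eq:T} and \eqref{eq:Wtail}, and absorb the terms with a factor $\lambda$. We obtain
\begin{equation}\label{eq:coercive}
 \sum_{j_1<j\le j_2}(\eps_j^2+d_j^*)\aleq\sigma+\eps_{j_1}^{2c'}+\eps_{j_2}^{2c'}.
\end{equation}
In particular $\sum_{j\in I'}\eps_j^2\aleq1$. By the pigeonhole principle we can choose $j_1,j_2$ as in \eqref{eq:ends} such that
\begin{equation}\label{eq:clean}
 \eps_j^2+\sum_{i=J}^0e^{-|i-j|}\sigma_i\aleq\ell^{-1}\qquad\text{for }j=j_1,j_2 .
\end{equation}
For this choice, the right-hand sides of \eqref{eq:coercive} and \eqref{eq:poho} are at most $C\sigma+o(1)$.

\emph{Step 3: the terms in \eqref{eq:poho} which are linear in $z$.} Let
\[
 \cL_\gamma f:=-\big(\cK^*(A'(\cK\gamma')\cK f')\big)'
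\]
be the linearization of $\cL$. Translation invariance in $t$ means that $\cL_\gamma\gamma'=(\cL\gamma)'$. By the decay of the kernel of $\cK$,
\[
 |\cL_\gamma(\chi\gamma')-\chi(\cL\gamma)'|\aleq e^{-2\theta|t-j_1|}+e^{-2\theta|t-j_2|}.
\]
So, by rotation invariance, \eqref{eq:z} and \eqref{eq:clean},
\[
 \int A'(D\gamma)Dz\cdot D(\chi\gamma')=\int\cL_\gamma(\chi\gamma')\cdot z\,d\nu=\int\chi(\cL\gamma)'\cdot z\,d\nu+o(1).
\]
Since $P$ and $P'$ are symmetric,
\[
 (\cL\gamma)'\cdot z+\cL\gamma\cdot P'z=h'\cdot z+(\cL\gamma)'\cdot(z-Pz).
\]
By \eqref{eq:h} and \eqref{eq:z}, $|h'|\aleq\eps_j$ on $\supp\chi_j$. Together with \eqref{eq:taylor} this shows that the linear terms add up to $O(\sum\eps_j^2)+o(1)$. Hence
\begin{equation}\label{eq:final}
 \Big|\int W_\gamma\cdot D(\chi\gamma')\Big|\le C\sigma+o(1).
\end{equation}

\emph{Step 4: the Pohozaev identity.} Since $A(\cK\gamma')\cdot\cK\gamma''=\frac1p(|\cK\gamma'|^p)'$, the integral in \eqref{eq:final} equals $H_{j_2}-H_{j_1}$, where
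\[
 H_j:=\int\Big(A(\cK\gamma')\cdot[\cK\partial_t,\eta_j]\gamma'-\tfrac1p\,\eta_j'\,|\cK\gamma'|^p\Big)\,d\nu .
\]
The integrand decays exponentially in $|t-j|$. If $\gamma'\equiv\xi$, then $H_j=-\frac{c_*}{p'}|\xi|^p$.

Let $j\in\{j_1,j_2\}$, and consider any sequence with $\lambda\to0$. Pass to a subsequence such that $F_j\to-c_*A(\xi)$ for some $\xi\neq0$. By \eqref{eq:clean}, Lemma~\ref{la:geodesic} applies at $j$, and $(\bar v-\gamma)(j+\cdot)\to0$ in $L^1_{loc}$. As $\gamma'$ has bounded derivatives, $\gamma'(j+\cdot)\to\xi$ locally, with as many derivatives as we need. It follows that
\[
 H_j=-\frac{c_*}{p'}\Big(\frac{|F_j|}{c_*}\Big)^{p'}+o(1).
\]
Since $|F_j|\ge\frac12$, \eqref{eq:final} gives $\big||F_{j_1}|-|F_{j_2}|\big|\le C\sigma+o(1)$.
\end{proof}

\appendix
\section{Basic estimates}\label{s:basic}
The kernel of $D$ is homogeneous of degree $-n-s$, so
\begin{equation}\label{eq:kernel}
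 |Df(x)|\aleq\int\frac{|f(y)|}{|x-y|^{n+s}}\,dy\qquad\text{for }x\notin\supp f .
\end{equation}
Let $S_j$ be a smooth Fourier cutoff to $|\xi|\aleq2^j$, and $\Delta_j:=S_j-S_{j-1}$. Let $f\in BMO$ with $Df\in L^{q_0}_{loc}$. Then $\nabla S_jf=\sum_{i\le j}\nabla\Delta_if$. Moreover $2^{js}\Delta_jf$ is the convolution of $Df$ with an $L^1$-normalized Schwartz kernel of scale $2^{-j}$. Hence, if $\fint_{B_\rho(x)}|Df|\le g$ for all $\rho\ge2^{-j}$, then for these $\rho$ and all $y$
\begin{equation}\label{eq:LP}
 \frac{|\nabla^k\Delta_jf(y)|}{(1+2^j|y-x|)^n}+\fint_{B_\rho(x)}|\nabla^k\Delta_jf|\aleq2^{j(k-s)}g .
\end{equation}
Also, $f-S_0f$ is the convolution of $Df$ with a kernel which is $O(|x|^{s-n})$ and decays rapidly at infinity. By Young's inequality this convolution maps $L^{q_0}$ to $L^2$, and $L^q$ to $L^r$. These facts give Poincar\'e's inequality in the following form.

\begin{lemma}\label{la:poincare}
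For $B=B_\rho(x)$,
\[
 \Big(\fint_B|f-(f)_B|^2\Big)^{\frac12}\aleq\sum_{k\ge0}2^{-k}b_f(x,2^k\rho).
\]
The same holds with the exponents $(r,q)$ in place of $(2,q_0)$. At a Lebesgue point $x$, $|f(x)-(f)_B|\aleq\sum_{k\in\Z}\min\{1,2^{-k}\}\,b_f(x,2^k\rho)$.
\end{lemma}

\begin{lemma}\label{la:comm}
If $\psi\in C_c^\infty(B_1)$ has bounded derivatives, then
\[
 \|[D,\psi]f\|_r+\sup_{|x|\ge2}|x|^{n+s}\,|[D,\psi]f(x)|\aleq\|Df\|_{q,B_2}+\int\frac{|f|}{(1+|x|)^{n+s}} .
\]
\end{lemma}
\begin{proof}
Let the right-hand side be $1$. The supremum is bounded by \eqref{eq:kernel}. Write $D=DS_0+D_1$. Here $DS_0$ is convolution with a kernel of size $O((1+|x|)^{-n-s})$, and $D_1$ is a pseudodifferential operator of order $s$ with injective principal symbol. Let $\tilde\psi\in C_c^\infty(B_2)$ equal $1$ on $B_{3/2}$. Local elliptic regularity gives $\|\tilde\psi f\|_{H^{s,q}}\aleq1$. Since $\frac nq-\frac nr<\min\{1,s\}$, the space $H^{s,q}$ embeds into $L^r\cap H^{s-1,r}$. As $[D_1,\psi]$ has order $s-1$, we get $\|[D,\psi](\tilde\psi f)\|_r\aleq1$. The remaining part is $-\psi D((1-\tilde\psi)f)$, which is bounded by \eqref{eq:kernel}.
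\end{proof}

\section{A pointwise chain rule}
In this section a bound for $Dh(x_0)$ means a uniform bound for the mollifications of $Dh$ at $x_0$, along a sequence of scales tending to zero. In our applications $h$ is a smooth function plus a linear combination, with coefficients depending on $x_0$, of finitely many fixed functions $h_i$. Each $Dh_i$ is locally integrable in the region considered. So the bounds hold in the usual sense at the common Lebesgue points.

\begin{lemma}\label{la:point}
Let $0$ be a Lebesgue point of $f\in BMO$, with $f(0)=0$ and $b_f(0,\rho)\aleq\min\{\rho^s,\rho^\theta\}$ for all $\rho>0$. Let $M\ge s+1$ be an integer. Assume that $\Phi(x,y)$ and its derivatives up to order $M$ are $O((1+|x|)^\theta(1+|y|)^2)$. Then $|D[\Phi(\cdot,f)](0)|\aleq1$.
\end{lemma}
\begin{proof}
The claim is clear if $\Phi$ is a linear function of $y$, so we may assume $\partial_y\Phi(0,0)=0$. Let $h=\Phi(\cdot,f)$. By Lemma~\ref{la:poincare}, $\fint_{B_R}|h|\aleq R^{3\theta}$ for $R\ge1$. Since $3\theta<s$, this gives $|S_0Dh(0)|\aleq1$. It remains to show that $|\Delta_jDh(0)|\aleq j^M2^{-j\theta}$ for $j\ge1$.

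Write $f_j=S_jf$ and $\omega_j=1+2^j|x|$. The kernel of $\Delta_jD$ is $2^{js}$ times an $L^1$-normalized Schwartz function of scale $2^{-j}$, all of whose moments vanish. In particular, powers of $\omega_j$ are harmless. By Appendix~\ref{s:basic}, for $k\ge1$ and $R\ge1$,
\begin{gather*}
 |\nabla^kf_j|\aleq j\,2^{j(k-s)_+}\omega_j^n,\qquad|f_j|\aleq2^{-j\theta}\omega_j^{n+1},\\
 \Big(\fint_{B_{2^{-j}R}}|f-f_j|^2\Big)^{\frac12}\aleq2^{-js}R^n .
\end{gather*}
Hence $|\partial_y\Phi(x,f_j)|\aleq2^{-j\theta}\omega_j^C$. Use Taylor's formula where $|f-f_j|\le1$, and the growth of $\Phi$ elsewhere. This gives
\[
 |h-\Phi(\cdot,f_j)|\aleq\omega_j^C\big(2^{-j\theta}|f-f_j|+|f-f_j|^2\big),
\]
which contributes $O(2^{-j\theta})$ to $\Delta_jDh(0)$.

For $\Phi(\cdot,f_j)$, by the vanishing moments it suffices to show
\[
 |\nabla^M[\Phi(\cdot,f_j)]|\aleq j^M2^{j(M-s-\theta)}\omega_j^C .
\]
The term $\partial_y\Phi\,\nabla^Mf_j$ satisfies this bound. Every other term is a derivative of $\Phi$ times a product $\prod_i\nabla^{k_i}f_j$, with $\sum k_i\le M$ and all $k_i<M$. For such a product, $\sum(k_i-s)_+\le M-s-\min\{1,s\}$.
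\end{proof}

\begin{lemma}\label{la:chain}
Let $\vartheta\in\{0,\alpha\}$ and $g>0$. Let $x_0$ be a Lebesgue point of $f\in BMO$ and of $Df$, with $|f(x_0)|\aleq\min\{1,g\}$ and
\[
 b_f(x_0,\rho)\aleq\min\{g\rho^s,\rho^\vartheta\}\quad(\rho\le1),\qquad b_f(x_0,\rho)\aleq\min\{1,g\}\rho^\theta\quad(\rho\ge1).
\]
Assume that $\Phi(x,y)$ and its derivatives up to order $M+2$ are $O((1+|y|)^2)$, and put
\[
 \mathcal R:=D[\Phi(\cdot,f)](x_0)-\partial_y\Phi(x_0,f(x_0))\,Df(x_0).
\]
If $g\ge1$, then $|\mathcal R|\aleq g^{1-\vartheta/s}$; in particular $|\mathcal R|\aleq g^{1-\kappa}$ for $\vartheta=\alpha$. If $g\le1$ and $\Phi=\Gamma(x,y)[y^{\otimes l}]$, where $l\in\{1,2\}$ and $\Gamma$ has bounded derivatives, then $|\mathcal R|\aleq g^l$.
\end{lemma}
\begin{proof}
Let $g\ge1$, $\tau:=g^{-1/(s-\vartheta)}$ and $f_0:=f(x_0)$. We apply Lemma~\ref{la:point} to $\tau^{-\vartheta}(f(x_0+\tau\cdot)-f_0)$ and to
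\[
 \tau^{-2\vartheta}\big(\Phi(x_0+\tau x,f_0+\tau^\vartheta y)-\Phi(x_0+\tau x,f_0)-\tau^\vartheta\partial_y\Phi(x_0,f_0)y\big).
\]
This function is the sum of a rescaled second-order Taylor remainder in $y$ and of
\[
 \tau^{-\vartheta}\big(\partial_y\Phi(x_0+\tau x,f_0)-\partial_y\Phi(x_0,f_0)\big)y.
\]
It has the required growth, since $\tau^{-\vartheta}\min\{1,\tau|x|\}\le(1+|x|)^\theta$. As $|D\Phi(\cdot,f_0)|\aleq1$, we obtain $|\mathcal R|\aleq1+\tau^{2\vartheta-s}\aleq g^{1-\vartheta/s}$. If $g\le1$, apply the case $g=1$ to $f/g$ and $g^{-l}\Phi(x,gy)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CR80} R.~Coifman, R.~Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980).
\bibitem{CRW76} R.~Coifman, R.~Rochberg, G.~Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976).
\bibitem{DR11} F.~Da Lio, T.~Rivi\`ere, \emph{Sub-criticality of non-local Schr\"odinger systems with antisymmetric potentials and applications to half-harmonic maps}, Adv. Math. 227 (2011).
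\bibitem{DS14} F.~Da Lio, A.~Schikorra, \emph{$n/p$-harmonic maps: regularity for the sphere case}, arXiv:1202.1151.
\bibitem{DS17} F.~Da Lio, A.~Schikorra, \emph{On regularity theory for $n/p$-harmonic maps into manifolds}, arXiv:1709.02329.
\bibitem{DF90} F.~Duzaar, M.~Fuchs, \emph{On removable singularities of $p$-harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).
\bibitem{Fuc93} M.~Fuchs, \emph{The blow-up of $p$-harmonic maps}, Manuscripta Math. 81 (1993).
\bibitem{HP70} R.~Harvey, J.~Polking, \emph{Removable singularities of solutions of linear partial differential equations}, Acta Math. 125 (1970).
\bibitem{Hel91} F.~H\'elein, \emph{R\'egularit\'e des applications faiblement harmoniques entre une surface et une vari\'et\'e riemannienne}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem{Iw92} T.~Iwaniec, \emph{$p$-harmonic tensors and quasiregular mappings}, Ann. of Math. 136 (1992).
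\bibitem{Lio85} P.-L.~Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, I}, Rev. Mat. Iberoamericana 1 (1985).
\bibitem{MS23} D.~Martino, A.~Schikorra, \emph{Regularizing properties of $n$-Laplace systems with antisymmetric potentials in Lorentz spaces}, arXiv:2305.05961.
\bibitem{MS26} D.~Martino, A.~Schikorra, \emph{Non-regularizing properties of $n$-Laplace systems with antisymmetric potentials in critical Lebesgue spaces}, arXiv:2608.23105.
\bibitem{MPS23} M.~Mi\'skiewicz, B.~Petraszczuk, P.~Strzelecki, \emph{Regularity for solutions of $H$-systems and $n$-harmonic maps with $n/2$ square integrable derivatives}, Nonlinear Anal. 232 (2023).
\bibitem{Riv07} T.~Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007).
\bibitem{SU81} J.~Sacks, K.~Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981).
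\bibitem{Sch14} A.~Schikorra, \emph{$L^p$-gradient harmonic maps into spheres and $SO(N)$}, arXiv:1404.0913.
\bibitem{SS17} A.~Schikorra, P.~Strzelecki, \emph{Invitation to $H$-systems in higher dimensions: known results, new facts, and related open problems}, EMS Surv. Math. Sci. 4 (2017).
\bibitem{Sgh26} D.~Schlagenhauf, \emph{A discontinuous solution of the critical $n$-Laplace system with antisymmetric potential}, arXiv:2608.24393.
\bibitem{Ste93} E.~M.~Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{Str94} P.~Strzelecki, \emph{Regularity of $p$-harmonic maps from the $p$-dimensional ball into a sphere}, Manuscripta Math. 82 (1994).
\bibitem{Tao01} T.~Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Internat. Math. Res. Notices (2001).
\bibitem{Tay91} M.~E.~Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Birkh\"auser, 1991.
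\bibitem{TW95} T.~Toro, C.~Wang, \emph{Compactness properties of weakly $p$-harmonic maps into homogeneous spaces}, Indiana Univ. Math. J. 44 (1995).
\end{thebibliography}

\end{document}
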